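# The linear Landau equation from Newton's laws with polynomially many collisions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ identical particles on the three-dimensional torus, at thermal equilibrium, all interacting through a weak short-range potential. We prove that a tagged particle converges to the diffusion of the linear Landau equation in a scaling where every particle has $N^c$ collisions per unit time. The previous derivation for this system allowed $(\log\log N)^{1/2}$ collisions. The proof does not expand in collision trees. It shows, by shadowing and an entropy estimate, that small random perturbations of the deterministic flow cannot be detected from the trajectory.

## 1. Introduction

### 1.1 The problem and earlier results

Let $N$ particles $z_i=(x_i,v_i)\in\mathbb T^3\times\mathbb R^3$ move under the Hamiltonian

$$H_N=\sum_i\frac{|v_i|^2}2+\lambda\sum_{i<j}\Phi\Big(\frac{x_i-x_j}{\varepsilon}\Big),\qquad N\varepsilon^2=\alpha,\qquad \lambda=\alpha^{-1/2}.$$

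A particle has about $\alpha$ collisions per unit time, each deflecting it by about $\alpha^{-1/2}$. The Landau equation is expected to hold whenever $1\ll\alpha\le\varepsilon^{-1}$. The endpoint $\alpha=\varepsilon^{-1}$ is the classical weak-coupling limit.

For interacting gases, the known results cover very few collisions.

- Catapano [C] derived the linear Landau equation for $\alpha\simeq(\log\log N)^{1/2}$. His proof builds on the hard-sphere theorem of Bodineau, Gallagher and Saint-Raymond [BGS], whose convergence rate was later improved by Fougères [F].
- Le Bihan [LB] derived the linearized Landau equation for $\alpha=o((\log\log N)^{1/6})$.
- The nonlinear Boltzmann equation has been derived for long times [DHM, DJW, O]. The quantitative versions reach about $\log\log N$ mean free times at most.
- In the weak-coupling and mean-field scalings there are consistency results [BPS, DS], which do not establish the limit on the kinetic time scale.

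Power-law scalings have been reached for fixed obstacles [KP, DR, LT], for a non-interacting background in dimension $d\ge4$ [BL], and for a truncated hierarchy with added noise [DL].

There is a structural barrier. After $k$ mean free times, the state of a particle depends on exponentially many others in $k$. Once $k\gg\log N$, it depends on the whole gas and its collision history is full of loops. To our knowledge, no kinetic limit for an interacting deterministic gas has been proved in this regime. We prove one for $k$ a power of $N$.

### 1.2 Results

Assume that $\Phi\in C^2(\mathbb R^3)$ is radial, nonincreasing, supported in the unit ball and not identically zero. Assume also that its profile on $[0,1]$ extends analytically to a neighbourhood of $[0,1]$. An example is $(1-|x|^2)_+^3$. From now on

$$\alpha=\varepsilon^{-\gamma}=N^{\gamma/(2+\gamma)},\qquad \gamma>0\text{ fixed}.$$

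Let $M$ be the standard Maxwellian, $m=M(v)\,dx\,dv$, and $\mu_n\propto e^{-H_n}$ the Gibbs measure of $n\le N$ particles. Write $w=v-v_*$. Let $v'$ be the outgoing velocity in a two-body collision with impact vector $\varepsilon b$. The linear Boltzmann and Landau operators are

$$L_\alpha f=\alpha\int M(v_*)|w|\int_{b\perp w,\,|b|<1}[f(x,v')-f(x,v)]\,db\,dv_*,$$

$$Lf=A\int M(v_*)\Big[\frac{P_w^\perp}{|w|}:\nabla_v^2f-\frac{4w}{|w|^3}\cdot\nabla_vf\Big]dv_* .$$

Here $P_w^\perp$ projects onto $w^\perp$, $A=\frac14\int_{\mathbb R^2}|\nabla\Psi|^2$, and $\Psi(b)=\int_{\mathbb R}\Phi(b,s)\,ds$.

**Theorem 1.** *There is $\gamma_0=\gamma_0(\Phi)>0$ such that the following holds for $0<\gamma\le\gamma_0$. Let $g_0\ge0$ satisfy $\int g_0\,dm=1$, and start Newton's equations from the law $g_0(z_1)\mu_N$. As $N\to\infty$, the path $z_1(\cdot)$ converges in law in $C([0,\infty);\mathbb T^3\times\mathbb R^3)$ to the diffusion with generator $v\cdot\nabla_x+L$ and initial law $g_0m$. In particular, the law of $z_1(t)$ converges weakly to $g(t)m$, where*

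$$\partial_tg+v\cdot\nabla_xg=Lg,\qquad g(0)=g_0 .$$

This follows from a form of molecular chaos that holds conditionally on a very precise record of the past of the *whole gas*. Let $[z]$ be $z$ with each coordinate rounded to a multiple of $\varepsilon^{3/2}$, and set $[z]=\infty$ if $|v|>\log(1/\varepsilon)$. Let $\mathcal F_t$ be generated by the $[z_i(k\tau)]$ with $i\le N$ and $0\le k\tau\le t$. The time step $\tau$ is a small power of $\varepsilon$, fixed in §1.4. Put

$$\mathcal M[t_1,t_2]=f(z_1(t_2))-f(z_1(t_1))-\int_{t_1}^{t_2}(v\cdot\nabla_xf+L_\alpha f)(z_1(s))\,ds .$$

**Theorem 2.** *For every $p\ge1$ there is $\gamma_p>0$ such that the following holds under $\mu_N$, for $0<\gamma\le\gamma_p$ and $N$ large. If $\|f\|_{C^2}+\|v\cdot\nabla_xf\|_\infty\le1$, $t\ge0$ and $t+\alpha^{-9/10}\le t_1\le t_2\le\alpha^p$, then*

$$\mathbb E\,\big|\mathbb E\big(\mathcal M[t_1,t_2]\mid\mathcal F_t\big)\big|\le\alpha^{-p}.$$

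The dynamics is the exact Newtonian one, with no noise and no truncation. The exponent $\gamma_0$ is small and not explicit. We do not reach $\gamma=1$, and we do not treat the nonlinear equation. Unlike [C], we assume an analytic profile, and we prove convergence of paths rather than $L^2$ convergence of densities.

### 1.3 Method

1. **Hidden noise (§6).** Displace a small fraction of the particles by independent random vectors of size $\varepsilon^{19/10}$. We show that the displacements are almost independent of the entire resulting trajectory, past and future, observed at resolution $\varepsilon^{3/2}$. Loops in the collision history do not affect this argument.
2. **Amplification (§7).** At the next collision, such a displacement turns the particle by an angle of about $\varepsilon^{9/10}\gg\varepsilon$. Its following flight is therefore drawn from a wide beam.
3. **One flight (§§4–5).** A wide beam meets the gas with Poisson statistics. This concerns only $O(\log\alpha)$ mean free times. Over that time, stationarity gives a linear Gronwall inequality for the influence of one particle.

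Step 1 draws on ideas from dynamical systems: Anosov–Bowen shadowing, Sinai's convexity for dispersing billiards, the anti-integrable limit [AA], Hill's formula [BT], and Pesin's link between entropy and Jacobians. Step 3 uses the Palm-measure idea of the Chen–Stein method. The cluster bound in §3 is of a standard kind; compare [BGSS].

### 1.4 Conventions

Fix $p$. For a small $a=a(\Phi)>0$, set

$$\delta=\lceil\varepsilon^{-a}\rceil^{-1},\quad \tau=\delta^6,\quad h=\tau^2,\quad \zeta=h^2,\quad \sigma=\varepsilon^{19/10},\quad \kappa=\varepsilon^{1/20},\quad \Lambda=\log(1/\varepsilon).$$

Let $T=\lceil\alpha^p\rceil+1$. Let $T_*$ be $(9p+9)\alpha^{-1}\log\alpha$, rounded up to a multiple of $\delta$.

We write $X\lesssim Y$ if $X\le\alpha^CY$ for small $\varepsilon$, with $C$ depending only on $\Phi$ and $p$. The letter $B$ denotes a quantity $\zeta^{-C}$ with $C$ depending only on $\Phi$. It may change from line to line.

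We first choose $a$ so small that $1/\zeta$ and each of the finitely many $B$'s are at most $\varepsilon^{-1/100}$. We then take $\gamma$ small compared with $a/p$, so that in particular $T\le\delta^{-1/2}$.

An event is *negligible* if its probability is $O(\varepsilon^{30})$. An *$s$-window* is an interval $[ks,(k+1)s]$. We write $\langle v\rangle=1+|v|$.

## 2. Two-body collisions

Let $r$ and $w$ be the relative position and velocity of two particles. Write the incoming line as $r(t)=\varepsilon b+(t-t_c)w$, with $b\perp w$ and $\rho=|b|<1$. Put $g=4\lambda/|w|^2$. The outgoing line is $\varepsilon b'+(t-t_c)w'$, where

$$w'=|w|(\cos\Theta\,\hat w+\sin\Theta\,\hat b),\qquad b'=\rho(\cos\Theta\,\hat b-\sin\Theta\,\hat w)-\mathcal T\hat w'.$$

The deflection $\Theta\in[0,\pi]$ and the delay $\mathcal T$ are

$$\Theta=\pi-2\arcsin\rho-2\int_{r_*}^1\frac{\rho\,dr}{r^2\sqrt P},\qquad \mathcal T=2\int_{r_*}^1\frac{dr}{\sqrt P}-2\sqrt{1-\rho^2}.$$

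Here $P=1-\rho^2/r^2-g\Phi(r)$ and $r_*$ is its unique zero. This zero is simple, so $\Theta$ and $\mathcal T$ are analytic in $(\rho,q)\in(0,1)^2$, where $q=g/(1+g)$. Perturbing the straight line gives

$$\Theta=\tfrac g2|\nabla\Psi(b)|+O(g^2),\qquad \Theta\le C\min(g,1).\tag{2.1}$$

**Lemma 2.1.** *We have $|L_\alpha f|\le C\|f\|_{C^2}$. On $\{|v|\le3\Lambda\}$, the Lipschitz constant of $L_\alpha f$ is $\lesssim\|f\|_{C^1}$. For $f\in C_c^\infty$, $L_\alpha f\to Lf$ pointwise.*

*Proof.* Averaged over the direction of $b$, the first two moments of $v'-v$ are

$$-\tfrac w2(1-\cos\Theta),\qquad \tfrac{|w|^2}8\sin^2\Theta\,P_w^\perp+\tfrac14(1-\cos\Theta)^2\,w\otimes w.$$

By (2.1), $|v'-v|\le C\sqrt\lambda$, $\alpha\Theta^2\le C|w|^{-4}$, and $\alpha\Theta^2\to4|\nabla\Psi|^2|w|^{-4}$. Taylor's formula and dominated convergence give the first and last claims. For the second, use $w$ as the integration variable. ∎

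**Lemma 2.2.** *There is a set $\Omega\subset[\zeta,1-\zeta]^2$, whose complement in the unit square has area $O(\zeta)$, with the following property. Within distance $1/B$ of $\Omega$, the derivatives of $\Theta$ and $\mathcal T$ of order at most five are bounded by $B$, and $\sin\Theta,\ |\partial_\rho\Theta|\ge1/B$.*

*Proof.* A function is *constructible* if it is a polynomial in globally subanalytic functions and logarithms of positive such functions. Convergent parameter integrals of constructible functions are constructible [CM, Theorem 1.3]. Hence $\Theta$ and $\mathcal T$ are constructible. We use two standard facts [DM].

- Finitely many subanalytic functions on the square are analytic off a closed one-dimensional subanalytic set $\Sigma$ containing the boundary. We may assume that each is identically zero or nowhere zero on each component of the complement. By Łojasiewicz's inequality, their derivatives, and the reciprocals of the nonzero ones, are bounded by powers of $1/\operatorname{dist}(\cdot,\Sigma)$. The $\eta$-neighbourhood of $\Sigma$ has area $O(\eta)$.
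- For constructible $F$, the sets $\{|F|\ge\eta\}$ meet every line in a uniformly bounded number of intervals. This is the o-minimality of $\mathbb R_{\rm an,exp}$.

The first fact gives the upper bounds. For the lower bounds, we claim that every constructible $F$ satisfies $|\{0<|F|<\eta\}|\le C\eta^c$ for some $c>0$.

Work on one component. Argue by induction on the degree of $F$ in the logarithms, and then on the number of monomials of top degree. Divide $F$ by the coefficient of one such monomial. By the first fact, it suffices to prove the claim for the quotient $\tilde F$. Its partial derivatives have fewer monomials of that degree, so they satisfy the claim.

If both partial derivatives vanish identically, $\tilde F$ is constant. Otherwise one of them has modulus at least $\sqrt\eta$ outside a set of area $C\eta^{c/2}$. On a line in the corresponding direction, the remaining set consists of boundedly many intervals. On each of them, $\{|\tilde F|<\eta\}$ has length at most $2\sqrt\eta$. This proves the claim.

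Apply it to $F=\Theta(\pi-\Theta)\partial_\rho\Theta$. This function is analytic, and it is not identically zero by (2.1). Take $\Omega=\{\operatorname{dist}(\cdot,\Sigma)\ge\zeta,\ |F|\ge\zeta^{1/c}\}$. ∎

Two states at the start of a window have a **good collision** in that window if their speeds are at most $\Lambda$, $(\rho,q)\in\Omega$, and $t_c$ lies in the window at distance at least $\zeta$ from its ends. Such a collision lasts at most $B\varepsilon$. Within distance $\varepsilon/B$ of these states, the two-body flow $\mathcal S$ over the window satisfies

$$|D\mathcal S|\le B\varepsilon^{-1},\qquad |D^2\mathcal S|\le B\varepsilon^{-2}.\tag{2.2}$$

The initial value problem is thus very unstable. The boundary value problem is stable.

**Lemma 2.3.** *Consider a good collision in an $h$-window. Let $y,y'\in\mathbb R^6$ be within $1/B$ of the initial and final positions of the pair. There is a two-body trajectory from $y$ to $y'$, unique among those whose parameters $(t_c,w,b)$ lie in a $1/B$-neighbourhood of the original ones. Its initial and final velocities are*

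$$V^-=-\partial_yS+\varepsilon E^-,\qquad V^+=\partial_{y'}S+\varepsilon E^+,\qquad \|S\|_{C^3}+\|E^\pm\|_{C^2}\le B.$$

*The function $\log|\det\partial_{y'}V^-|$ is $B$-Lipschitz. The second derivative of $S$ in a direction $(\xi,\xi')$ satisfies*

$$D^2S[\xi,\xi']\ge h^{-1}(|\xi'|-|\xi|)^2.\tag{2.3}$$

*The same holds for one free particle, with $S=|y'-y|^2/2h$.*

*Proof.* The centre of mass $X$ moves freely. The initial and final relative positions are

$$(r,r')=\big(eb-t_cw,\ eb'+(h-t_c)w'\big)\quad\text{at }e=\varepsilon .$$

Treat $e$ as a parameter. At $e=0$, the pair $(r,r')$ determines $t_c$ and

$$(w,w')=h^{-1}(|r|+|r'|)\,(-\hat r,\hat r').$$

The map $b\mapsto w'$ has singular values $|w||\partial_\rho\Theta|$ and $|w|\sin\Theta/\rho$, both at least $1/B$. So at $e=0$ the derivative of $(t_c,w,b)\mapsto(r,r')$ has inverse bounded by $B$. The inverse function theorem with parameter $e$ gives existence, uniqueness and the formulas for $V^\pm$, with

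$$S=\frac{|X'-X|^2}h+\frac{(|r|+|r'|)^2}{4h}.$$

We have $dr\,dw=\varepsilon^2|w|\,dt_c\,db\,dw$. Hence $|\det\partial_{y'}V^-|$ equals $h^{-3}\varepsilon^2|w|$ divided by the Jacobian of $(t_c,w,b)\mapsto(r,r')$. Its logarithm is therefore $B$-Lipschitz.

Let $(\eta,\eta')$ be a variation of $(r,r')$, split into components parallel and orthogonal to $r$ and $r'$. The second derivative of $\frac12(|r|+|r'|)^2$ is at least

$$(\eta_\parallel+\eta'_\parallel)^2+|\eta_\perp|^2+|\eta'_\perp|^2\ge(|\eta'|-|\eta|)^2 .$$

Since $|\xi|^2=2|\delta X|^2+\frac12|\eta|^2$, the triangle inequality gives (2.3). ∎

## 3. Equilibrium estimates

Given $z_1$, the other particles have density proportional to $e^{-W}$ with respect to $\mu_{n-1}$. Here $W\ge0$, and $W=0$ with probability $1-O(N\varepsilon^3)$. Hence

$$\mu_n\le2\,m\otimes\mu_{n-1},\qquad \|\mu_n(\,\cdot\mid z_1)-\mu_{n-1}\|_{TV}\le C\alpha\varepsilon .\tag{3.1}$$

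If two paths have speeds at most $V$ during a time $s\ge\varepsilon$, then

$$\big|\{\text{translations of one path that bring it within }3\varepsilon\text{ of the other}\}\big|\le C\varepsilon^2(1+V)s.\tag{3.2}$$

In a given window, join two particles if they come within distance $\varepsilon$. The connected components of this graph are the **clusters**.

**Lemma 3.1.** *Under $\mu_n$, $n\le N$, the following hold on $[0,T]$ outside a negligible event.*

*(a) All speeds are at most $\Lambda$.*

*(b) For given $c>0$ and $\varepsilon\le s\le\varepsilon^c/\alpha$, all clusters in $s$-windows have fewer than $k_0(c)$ particles.*

*(c) $|v_i(t)-v_i(t')|\le\alpha^{-1/30}$ whenever $|t-t'|\le\alpha^{-9/10}$.*

*Moreover, in (b), the cluster of a given particle in a given window has at least $k$ particles with probability at most $C_c(\alpha s)^{k-1}$, for $k=2,3,4$.*

*Proof.* (a) Use Gaussian tails at times spaced by $\varepsilon^5$, and the bound $CN/\varepsilon$ on accelerations.

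(b) Let $k$ particles evolve by themselves, with fixed initial velocities bounded by $V\ge1$. By conservation of energy, the speeds in any subsystem stay below $C_kV$. At the first time the graph is connected, the particles split into two connected groups that touch and have not interacted before. Each group is a cluster under its own dynamics, and their relative translation is constrained by (3.2). By induction, the initial positions that give one cluster have volume at most $C_k(\varepsilon^2Vs)^{k-1}$.

By (3.1), $k$ given labels therefore form a cluster under their own dynamics with probability at most $C_k(\varepsilon^2s)^{k-1}$. The first component to reach size $k_0$ contains such a set, of size between $k_0$ and $2k_0$. This has probability at most $C_{k_0}N(\alpha s)^{k_0-1}$ per window, which proves (b) for $k_0$ large. Summing over sizes from $k$ to $k_0$ proves the last assertion.

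(c) We claim that in an isolated system of $k$ particles in $\mathbb R^3$, no velocity ever changes by more than $C_k\sqrt\lambda$. Rescale so that $\lambda=\varepsilon=1$, and fix $Q\ge4$. There is $R\in[1,Q^{k^2}]$ such that no initial relative speed lies in $(R,QR]$. Group the particles into classes whose relative speeds are at most $R$.

As long as all velocities have changed by less than $QR/4$, two particles of different classes interact for a total time at most $4/(QR)\le1$. Let $E$ be the energy of a class, in the frame moving with the initial velocity of one of its members. Then $E(0)\le C_kR^2$, and $|\frac d{dt}\sqrt E|$ is at most $C_k$ times the external force. So all velocities have changed by at most $C'_kR$, with $C'_k$ independent of $Q$. Taking $Q>8C'_k$ proves the claim by continuity.

Apply the claim to the clusters of windows of length $\alpha^{-11/10}$. By (a) and (b), they have bounded size and do not wrap around the torus. In time $\alpha^{-9/10}$, the total change is $O(\alpha^{1/5-1/4})$. ∎

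In a given window, call $j$ a **candidate** for $i$ if the straight lines issued from their initial states come within $\varepsilon+\varepsilon^{5/4}$. Call $i$ **typical** if one of the following holds:

- it has no candidate and its cluster is $\{i\}$;
- it has exactly one candidate $j$, its cluster is $\{i,j\}$, and the pair has a good collision.

If $i$ is typical, then the initial states, known to precision $O(\varepsilon^{4/3})$, determine whether it collides and with whom. It suffices to test whether the approximate straight lines come within $\varepsilon$.

**Lemma 3.2.** *For $s\in\{h,\tau,\delta\}$ and any $s$-window,*

$$\mathbb E\big[(1+\#\{\text{candidates for }1\})\,\mathbf 1_{1\text{ is not typical}}\big]\lesssim s^2 .$$

*Proof.* By (3.1) and (3.2), the expected number of pairs of candidates is $\lesssim s^2$.

The parameters of a candidate have intensity at most $C\alpha|w|M(v)M(v_*)\,dt_c\,db\,dv\,dv_*$. Under this weight, $q$ has density $O(1/\lambda)$. By Lemma 2.2, the expected number of candidates without a good collision is $\lesssim\zeta\le s^2$.

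A good candidate occurs with expectation $\lesssim s$. By (3.1), we may treat the remaining particles as an independent translation-invariant gas. By (3.2), that gas touches the two-body trajectories with probability $\lesssim s$.

Finally, if particle 1 has no candidate but is not isolated, its cluster has at least three particles. This has probability $\lesssim s^2$. ∎

## 4. The influence of one particle

A **tube** is a set $\{(t,x):t\in J,\ |x-y-tv|\le\varepsilon\}$, where $|v|\le2\Lambda$ and $J$ is an interval of length at most $3T_*$. The *trace* of an evolution is the set of triples $(j,t,x_j(t))$.

The **cone** $\Delta_s(Z,i)$ is the symmetric difference of the traces on $[0,s]$ of two evolutions: the one from $Z$, and the one from $Z$ with particle $i$ deleted. Let $\|\Delta\|$ be the least number of sets $\{j\}\times\text{tube}$ that cover it. Backward cones are defined by time reversal.

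**Lemma 4.1.** *There is $C=C(\Phi)$ such that, for $n\le N$ and $s\le3T_*$,*

$$\mathbb E_{\mu_n}\big[\langle v_1\rangle^3\,\|\Delta_s(Z,1)\|\big]\le Ce^{C\alpha s}\lesssim1 .$$

*Proof.* Let $c_k$ be the maximum over $n\le N$ of the left side at $s=k\varepsilon$. Conservation of energy shows that $\|\Delta_s\|$ has $L^4$ norm at most $\varepsilon^{-6}$. So $c_k$ is finite, and negligible events contribute $o(1)$. We work on the event of Lemma 3.1 for the full evolution, using (b) for $\varepsilon$-windows.

Let $\Gamma_l$ be the evolution in which particle 1 is deleted at time $l\varepsilon$. We pass from $\Gamma_0$ to $\Gamma_k$ one step at a time. Let $\mathcal C$ be the cluster of 1 in $[l\varepsilon,(l+1)\varepsilon]$, in the full evolution.

If $\mathcal C=\{1\}$, then $\Gamma_l$ and $\Gamma_{l+1}$ differ only by a straight piece of the path of 1. One tube covers any run of consecutive such pieces.

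The other case has probability at most $C\alpha\varepsilon$. Let $\Gamma'$ be the evolution in which all of $\mathcal C$ is deleted at time $l\varepsilon$. It is obtained from $\Gamma_l$ by deleting $\mathcal C\setminus\{1\}$ at time $l\varepsilon$. Since $\mathcal C$ is isolated, it is also obtained from $\Gamma_{l+1}$ by deleting $\mathcal C\setminus\{1\}$ at time $(l+1)\varepsilon$, up to a bounded number of tubes inside the window.

Fix either of these two times. The full configuration $Z$ at that time has law $\mu_n$. By Lemma 3.1(c), we may evaluate the weight $\langle v_1\rangle^3$ at that time, at the cost of a factor 8.

List $\mathcal C\setminus\{1\}$ as $j_1,j_2,\dots$, with $j_1$ the fastest. The cluster has bounded size, so its velocities change by $O(\lambda)$ during the window. Hence

$$|x_{j_1}-x_1|\le C\varepsilon\langle v_1\rangle\langle v_{j_1}\rangle,\qquad |x_{j_r}-x_1|\le C\varepsilon\Lambda .$$

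Delete the particles in this order. The $r$-th deletion costs at most

$$\big\|\Delta_{(k-l)\varepsilon}\big(Z\setminus\{1,j_1,\dots,j_{r-1}\},\,j_r\big)\big\|.$$

Sum over all choices of labels that satisfy the distance constraints. Use (3.1) to integrate out the particles $1,j_1,\dots,j_{r-1}$. For $r=1$, the weighted expectation is at most $CN\varepsilon^3c_{k-l}$. For $r\ge2$, it is at most $(CN\varepsilon^3\Lambda^3)^rc_{k-l}$. Since $N\varepsilon^3=\alpha\varepsilon$,

$$c_k\le C(1+\alpha k\varepsilon)+C\alpha\varepsilon\sum_{l\le k}c_l .$$

The discrete Gronwall inequality concludes the proof. ∎

By exchangeability, for $i\ne j$,

$$\mathbb P\big(\text{deleting }j\text{ changes the path of }i\text{ within time }3T_*\big)\lesssim1/N\quad\text{under }\mu_N.\tag{4.1}$$

## 5. What a straight line sees

A **line** is a path $\ell(t)=y+tv$ that does not act on the gas. We use the following observation twice. Suppose a line passes within $d\ge\varepsilon$ of a fixed space-time point, and within $2\varepsilon$ of a fixed tube at a time lag between $s_0$ and $3T_*$. Dividing the displacement by the lag shows that

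$$v\text{ lies within }Cd/s_0\text{ of a fixed straight line in }\mathbb R^3.\tag{5.1}$$

At speeds $O(\Lambda)$ only one periodic image matters, because $\Lambda T_*\to0$.

**Lemma 5.1.** *Let $Z\sim\mu_n$, $v\sim M$ and a uniform unit vector $e$ be independent. Put $\ell(t)=x_1+\varepsilon e+tv$. The probability that $e\cdot(v-v_1)>0$ and that the cone of particle 1 comes within $\varepsilon$ of $\ell$ at a time in $(0,3T_*]$ is $\lesssim\varepsilon^{1/2}$. The same holds backward in time, with the opposite sign.*

*Proof.* Except with probability $\lesssim\varepsilon^{1/2}$, particle 1 is isolated until time $\varepsilon^{1/2}$. Up to that time its cone is its own straight path, which moves away from $\ell$. At later times, (5.1) shows that each tube is approached with probability $O(\varepsilon)$. The cone is independent of $v$, so Lemma 4.1 applies. ∎

Fix a time interval $J$ of length $T_*$. An **entrance** on $\ell$ is a pair $(t,k)$, with $t\in J$, at which $|x_k-\ell|$ decreases through $\varepsilon$. Tangential contacts have probability zero. Invariance of $\mu_n$ gives the flux formula

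$$\mathbb E\sum_{(t,k)}F\big(t,z_k(t),Z(t)\setminus k\big)=\int_Jdt\int\nu(dz)\,\mathbb E\big[F(t,z,Z\setminus1)\mid z_1=z\big].\tag{5.2}$$

Here $\nu=n\varepsilon^2|v-v_*|M(v_*)\,db\,dv_*$ is a measure on the incoming states at distance $\varepsilon$ from $\ell(t)$.

Fix $f,t_1,t_2$ as in Theorem 2. Let $\mathfrak t$ be the first entrance time, or $\infty$ if there is none. Let $v'$ be the velocity that a two-body collision at this entrance would produce. Define the bounded quantity

$$X(\ell,Z)=\mathbf 1_{\mathfrak t\in[t_1,t_2]}\big[f(\ell(\mathfrak t),v')-f(\ell(\mathfrak t),v)\big]-\int_{J\cap[t_1,t_2]}\mathbf 1_{t\le\mathfrak t}\,L_\alpha f(\ell(t),v)\,dt .$$

A **beam** is a probability measure $\mathfrak b$ on lines of speed at most $2\Lambda$ with the following property. For every tube, the lines that come within $2\varepsilon$ of it during $J$ have mass at most $\kappa$.

**Lemma 5.2.** *(a) Let $N-2\le n\le N$, and let $\pi$ be a measure on beams with $\int\mathfrak b\,\pi(d\mathfrak b)\lesssim m$. Then*

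$$\int\pi(d\mathfrak b)\;\mathbb E_{\mu_n}\Big|\int X(\ell,Z)\,\mathfrak b(d\ell)\Big|^2\lesssim\kappa .$$

*(b) Under $\mu_N$, particle 1 has no contact during a given interval of length $s\le T_*$ with probability at most $2e^{-\alpha s}+\alpha^C\kappa$.*

*Proof.* Let $\mathbf E$ denote integration over $\pi$, over two independent lines $\ell,\tilde\ell\sim\mathfrak b$, and over $Z$. Let $F_t$ be a bounded function of the two lines and of the times and states of their entrances strictly before $t$. Let $\psi(t,\ell,z)$ be bounded. We claim that

$$\Big|\mathbf E\sum_{(t,k)\text{ on }\ell}F_t\,\psi(t,\ell,z_k(t))-\mathbf E\int_JF_t\Big(\int\psi\,d\nu\Big)dt\Big|\lesssim\kappa .\tag{5.3}$$

By running the dynamics backward, regard $F_t$ as a function of the configuration at time $t$, with any number of particles.

In the sum, replace $F_t(Z(t))$ by $F_t(Z(t)\setminus k)$. This changes a term only if the backward cone of $k$ comes within $\varepsilon$ of $\ell$ or $\tilde\ell$ before time $t$. For $\ell$, the error is $\lesssim\varepsilon^{1/2}$, by (5.2) and Lemma 5.1. For $\tilde\ell$, it is $\lesssim\kappa$, by (5.2), the beam property and Lemma 4.1.

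In the integral, replace $F_t(Z(t))$ by $F_t(Z(t)\setminus1)$. The beam property and Lemma 4.1 again bound the error by $\lesssim\kappa$.

By (5.2) and (3.1), both terms now equal

$$\mathbf E\int_J\big(\mathbb E_{\mu_{n-1}}F_t\big)\Big(\int\psi\,d\nu\Big)dt$$

up to $\lesssim\varepsilon$. This proves (5.3).

(a) Let $X_t$ and $\tilde X_t$ be the functionals of the two lines, accumulated up to time $t$. By (5.2), they almost surely do not jump together unless $\ell=\tilde\ell$, which has measure $\lesssim\kappa$. Otherwise

$$X\tilde X=\int\tilde X_{t-}\,dX_t+\int X_{t-}\,d\tilde X_t .$$

Apply (5.3) to the first term, with $F_t=\tilde X_{t-}\mathbf 1_{t\le\mathfrak t}\mathbf 1_{[t_1,t_2]}(t)$ and $\psi$ the jump of $f$. Since $\int\psi\,d\nu=(n/N)L_\alpha f$, this term has mean $\lesssim\kappa$ in modulus. The second term is symmetric.

(b) By (3.2), the measure $m$ conditioned on $|v|\le\Lambda$ is a beam. The mass of $\nu$ is at least $\alpha$. Apply (5.3) with $J=[0,T_*]$, $\psi=1$ and $F_t=e^{\alpha t}\mathbf 1_{t\le\min(s,\mathfrak t)}\lesssim1$. This gives $e^{\alpha s}\,\mathbb P(\mathfrak t>s)\le1+\alpha^C\kappa$. Conclude with (3.1). ∎

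## 6. Small random kicks cannot be detected

Fix $t_0\in\delta\mathbb Z\cap(0,T)$ and let $\mathcal K=\{1,\dots,\lceil\delta^2N\rceil\}$. Let $U=(U_i)_{i\in\mathcal K}$ be independent, uniform in the unit ball, and independent of $Z(0)\sim\mu_N$.

At time $t_0$, take each $i\in\mathcal K$ in turn and move $x_i$ to $x_i+\sigma U_i$. Accept this **kick** only if both the old and the new position are at distance greater than $\varepsilon$ from all other particles. Each step preserves $\mu_N$: if we also reverse $U_i$ upon acceptance, the step becomes a measure-preserving involution.

Let $\hat Z(t)$ be the resulting right-continuous trajectory. Its **record** is

$$\hat{\mathcal O}=\big([\hat z_i(k\tau)]\big)_{i\le N,\ 0\le k\tau\le T}.$$

Write $\mathsf I$ for mutual information and $\operatorname{Ent}$ for Shannon entropy.

**Proposition 6.1.** $\ \mathsf I(U;\hat{\mathcal O})\lesssim N\tau$.

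*Proof.* We construct an initial datum $W$ that is almost independent of $U$ and almost determines $\hat{\mathcal O}$. The state at the start of every window has law $\mu_N$, so §3 applies to $\hat Z$. In Steps 1–3 we assume that all speeds are at most $\Lambda$.

**Step 1. Few particles are irregular.** Call a cluster of a $\tau$-window *regular* if it has at most three particles, each of them is typical in every $h$-subwindow, and it has at most two collisions. Call the particles of all other clusters *irregular*. We claim that in each $\tau$-window

$$\mathbb E\,\#\{\text{irregular particles}\}\lesssim N\tau^3.\tag{6.1}$$

Clusters with at least four particles contribute $\lesssim N\tau^3$, by Lemma 3.1. Failures of typicality contribute $\lesssim N(\tau/h)h^2=N\tau^3$, by Lemma 3.2.

It remains to consider three successive good collisions among at most three particles. The same pair cannot collide twice in a row. So if the middle collision involves $j$ and $k$, the third particle $i$ takes part in the other two, and flies straight between them. Its line comes within $\varepsilon$ of the two-body trajectories of $j,k$ at two times at least $h$ apart.

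Fix $z_j,z_k$ at the start of the middle subwindow, and discretize the two times at mesh $\varepsilon/\Lambda$. Each choice of times confines $z_i$ to a volume $C\varepsilon^6h^{-3}$. The expected number of such triples is therefore

$$\lesssim h^{-1}\cdot N^3\varepsilon^2\cdot\varepsilon^4h^{-3}\lesssim h^{-4}\le N\tau^3 .$$

This proves (6.1).

**Step 2. Replace irregular interactions by instructions.** Let $\mathcal D$ be the following discrete data:

- the set of rejected kicks;
- the pair and the subwindow of every collision in a regular cluster;
- for every $\tau$-window and every irregular particle, a *correction*. This is the difference between its true final state and its final state under free flight, rounded to precision $\varepsilon^{10T/\tau}$.

Given $(\mathcal D,U)$, define the *instructed dynamics* from any initial datum as follows. In each subwindow the listed pairs follow the two-body flow, and all other particles fly freely. The corrections are added at the end of each $\tau$-window. The accepted kicks are added at time $t_0$.

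With unrounded corrections, this dynamics started from $Z(0)$ would reproduce $\hat Z$ at the times $k\tau$, and on regular clusters at all times. By (2.2), one $\tau$-window multiplies small errors by at most $\varepsilon^{-3}$ in the supremum norm. So the instructed trajectory $\tilde Z$ from $Z(0)$ differs from the unrounded one by at most $\varepsilon^{10}$.

**Step 3. Remove the kicks by shadowing.** Let $n_*=T/h$. Let $x^n$ be the vector of all positions at time $nh$, just before any correction or kick. Let $c^n$ and $e^n$ be the position and velocity increments at that time. At time $t_0$, $c^n$ includes the accepted kicks.

Assemble the functions of Lemma 2.3, over the listed pairs and the free particles of subwindow $n$, into $V_n^\pm$ and $S_n$. Near $\tilde Z$, instructed trajectories are the solutions of

$$R_n(x,U):=V^+_{n-1}(x^{n-1}+c^{n-1},x^n)+e^n-V^-_n(x^n+c^n,x^{n+1})=0,\qquad 0<n<n_* .$$

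Hold $x^0$ and $x^{n_*}$ fixed, and use Euclidean norms. Each particle position enters a bounded number of one- or two-body terms. Hence $D_xR$ is $B$-Lipschitz in operator norm, and it differs from the Hessian of $\sum_nS_n$ by at most $B\varepsilon$.

By (2.3) and the triangle inequality, the quadratic form of that Hessian is at least

$$h^{-1}\sum_n\big(|\xi^{n+1}|-|\xi^n|\big)^2\ \ge\ h^{-1}n_*^{-2}\sum_n|\xi^n|^2 ,$$

because $\xi^0=0$. Thus $\|(D_xR)^{-1}\|\le B$, **whatever the collision graph**.

The positions $\tilde x$ of $\tilde Z$ satisfy $R(\tilde x,U)=0$, so $|R(\tilde x,0)|\le B\sigma\sqrt N$. The contraction principle gives a solution $x'$ of $R(x',0)=0$ with $|x'-\tilde x|\le B\sigma\sqrt N$. For either value of the kicks, the solution is unique in a ball of radius $1/B$.

Let $Z'$ be the corresponding instructed trajectory, which has no kicks, and put $W=Z'(0)$. Since $\sigma\sqrt N=\alpha^{1/2}\varepsilon^{9/10}$,

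$$\sum_i|z_i'(k\tau)-\hat z_i(k\tau)|^2\le\varepsilon^{8/5}\quad\text{for every }k.\tag{6.2}$$

For fixed $(\mathcal D,U)$, the map $Z(0)\mapsto W$ is injective on the set of data that produce $\mathcal D$. Indeed, $W$ and $\mathcal D$ determine $Z'$. Two preimages would give two solutions of $R(\cdot,U)=0$ with the same endpoints. Their positions and collision parameters would be within $\varepsilon^{4/5}$ of those of $Z'$, so they coincide by uniqueness.

Locally, this map is the restriction of a diffeomorphism that preserves $(x^0,x^{n_*})$. Its Jacobian is therefore $\operatorname{Jac}=\mathcal J(\tilde Z)/\mathcal J(Z')$, where

$$\mathcal J=\Big|\det\frac{\partial x^{n_*}}{\partial v^0}\Big|=\frac{|\det D_xR|}{\prod_{n=0}^{n_*-1}|\det\partial_{y'}V_n^-|}.$$

To check this formula, note that on $\{R=0\}$ the determinant of $\partial x^{n_*}/\partial x^1$ is, up to sign, $\det D_xR$ divided by $\det\partial R/\partial(x^2,\dots,x^{n_*})$. The last matrix is block triangular. The factor with $n=0$ comes from $v^0=V_0^-(x^0,x^1)$.

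The matrix $D_xR$ has size at most $3Nn_*$, and its inverse and Lipschitz constant are bounded by $B$. With Lemma 2.3, this gives $|\log\operatorname{Jac}|\le BN\varepsilon^{4/5}$. Also, $W$ and $Z(0)$ have the same positions, so (6.2) controls their difference in energy. Thus

$$|\log\operatorname{Jac}|+|H_N(W)-H_N(Z(0))|\le N\varepsilon^{1/2}.\tag{6.3}$$

On the negligible event that some speed exceeds $\Lambda$, set $\mathcal D=\dagger$, $W=Z(0)$ and $\operatorname{Jac}=1$.

**Step 4. The instructions and the record are cheap to describe.** We claim that

$$\operatorname{Ent}(\mathcal D,\hat{\mathcal O}\mid W)\lesssim N\tau.\tag{6.4}$$

A random list of labels with expected length $k$, carrying marks from an alphabet of size $e^Q$, has entropy at most $C(k+1)(\log N+Q)$. We reveal the data in the following order.

First reveal whether $\mathcal D=\dagger$, and in that case the whole record. This costs $O(1)$. Then reveal the rejected kicks, which costs $\lesssim N\varepsilon$.

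Next reveal the irregular particles and their corrections. By (6.1), this costs $\lesssim N\tau^3\cdot\tau^{-1}$ per window. Reveal also the regular clusters of size three and their collisions. By Lemma 3.1, this costs $\lesssim N\tau^2$ per window.

Now proceed forward in time. The state $Z'(k\tau)$ can be computed from $W$ and the instructions for earlier windows. We have $[\hat z_i(k\tau)]=[z_i'(k\tau)]$, except in two cases:

- $\hat z_i(k\tau)$ is within $\varepsilon^{8/5}$ of a rounding boundary, which has probability $\lesssim\varepsilon^{1/10}$;
- the two states differ by at least $\varepsilon^{8/5}$, which by (6.2) happens for at most $\varepsilon^{-8/5}\le N\varepsilon^{2/5}$ particles.

So the record at time $k\tau$ costs $\lesssim N\tau^2$.

This record predicts the partner of every particle that is typical in the next $\tau$-window. For a regular pair it also predicts the subwindow, because $t_c$ is at least $\zeta$ from the ends of that subwindow. By Lemma 3.2, listing the exceptions costs $\lesssim N\tau^2$. This completes the instructions for that window. Summing over the $T/\tau$ windows proves (6.4).

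**Step 5. Conclusion.** Let $\mathfrak u$ be the density of $U$. By Step 3, the joint density of $(W,U,\mathcal D)$ is $\mu_N(Z(0))\,\mathfrak u(U)/\operatorname{Jac}$. Dividing by the conditional probability of $\mathcal D$ given $(W,U)$ yields the density of $(W,U)$. Its relative entropy with respect to $\mu_N\otimes\mathfrak u$ is therefore

$$\mathbb E\big[H_N(W)-H_N(Z(0))-\log\operatorname{Jac}\big]+\operatorname{Ent}(\mathcal D\mid W,U)\lesssim N\tau,$$

by (6.3) and (6.4). Mutual information is at most the relative entropy with respect to any product measure. Hence

$$\mathsf I(U;\hat{\mathcal O})\le\mathsf I(U;W)+\operatorname{Ent}(\hat{\mathcal O}\mid W)\lesssim N\tau.\qquad∎$$

## 7. Proof of Theorem 2

### 7.1 Decomposition into flights

Rounding $t_1$ and $t_2$ to multiples of $\delta$ changes $\mathcal M$ by $\lesssim\delta$ in $L^1$. So assume that they are multiples of $\delta$.

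Call a $\delta$-window *active* if $v_1$ takes different values at its two ends. For $I=[t_0,t_0+\delta]$, let $t'$ be the end of the next active window, or $t_0+\delta+T_*$ if that is earlier. Put

$$Y_I=\mathbf 1_{I\text{ active}}\ \mathcal M\big([t_0+\delta,t']\cap[t_1,t_2]\big).$$

This is a bounded function of the path of particle 1.

Suppose that every interval of length $T_*$ in $[t_1-T_*,t_2+T_*]$ contains an active window. Then the sum telescopes:

$$\mathcal M[t_1,t_2]=\sum_{I\subset[t_1-T_*,\,t_2]}Y_I .$$

A typical window with a contact is active. By Lemmas 3.2 and 5.2(b), the supposition fails with probability at most $C\alpha^{p+1}e^{-\alpha T_*/3}+\alpha^C\delta$. In every case the sum telescopes into at most $2+T/T_*$ pieces, so it is $O(\alpha^{p+1})$. By the choice of $T_*$,

$$\mathbb E\Big|\mathcal M[t_1,t_2]-\sum_IY_I\Big|\le C\alpha^{-p-1}+\alpha^C\delta .\tag{7.1}$$

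All these windows have $t_0>t$. We shall prove that for each of them

$$\mathbb E\big|\mathbb E(Y_I\mid\mathcal F_t)\big|\lesssim\delta^2 .\tag{7.2}$$

There are at most $T/\delta$ windows. So (7.1) and (7.2) bound the quantity in Theorem 2 by $C\alpha^{-p-1}+\alpha^C\delta$. The exponent $C$ does not depend on $\gamma$. Theorem 2 follows once $\gamma<a/(C+p+1)$.

### 7.2 The effect of one kick

Fix $I$, and regard $Y=Y_I$ as a function of the configuration $Z$ at time $t_0$. Let $Z^u$ be $Z$ with $x_1$ replaced by $x_1+\sigma u$. Let $\mathcal O(Z)$ be the record of the evolution from $Z$ on $[t_0,T]$. Integrals $du$ are with respect to the uniform probability on the unit ball.

**Lemma 7.1.** *There is a bounded function $\Pi$ such that, for independent $Z\sim\mu_N$ and $u$,*

$$\mathbb E\big|Y(Z^u)-\Pi(\mathcal O(Z),u)\big|\lesssim\delta^2,\qquad \mathbb E\Big|\int\Pi(\mathcal O(Z),u)\,du\Big|\lesssim\delta^2 .$$

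*Proof.* By (3.1), the law of $Z^u$ is within $C\alpha\varepsilon$ of $\mu_N$. By Lemma 3.2, at a cost $\lesssim\delta^2$ we may assume that particle 1 is typical in $I$ for both $Z$ and $Z^u$. It then has the same partner in both, or none.

Let $\mathcal G_j$ be the event that $(z_1,z_j)$ has a good collision in $I$. On $\mathcal G_j$, let $\ell_j^u$ be the outgoing line of particle 1 in the two-body evolution of the shifted pair. Let $\omega_j$ be the evolution of $Z\setminus\{1,j\}$. With $J=[t_0+\delta,t_0+\delta+T_*]$, put

$$X^u=\sum_j\mathbf 1_{\mathcal G_j}\,X(\ell_j^u,\omega_j).$$

**(i) Given $(z_1,z_j)$, the law of $\ell_j^u$ is a beam.** The shift changes $b$ by $(\sigma/\varepsilon)P_w^\perp u$. So the outgoing velocity is

$$v'+(\sigma/\varepsilon)Qu+O(B\sigma^2/\varepsilon^2),$$

where the matrix $Q$ has two singular values at least $1/B$. All these lines pass within $B\varepsilon$ of one space-time point, which precedes $J$ by at least $\zeta$. By (5.1), approaching a given tube confines the velocity to within $B\varepsilon$ of a straight line. This has probability at most $B\varepsilon^2/\sigma\le\kappa$.

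**(ii) The average of $X^u$ is small.** Let $\pi$ be the measure on beams obtained from $N\,m\otimes m$ restricted to $\mathcal G_j$. On these pairs, the shift and the two-body flow over $I$ preserve $m\otimes m$. Integrating out the final state of $j$ with (3.2) gives $\int\mathfrak b\,\pi(d\mathfrak b)\lesssim m$. By (3.1), Lemma 5.2(a) and the Cauchy–Schwarz inequality,

$$\mathbb E\Big|\int X^u\,du\Big|\lesssim\kappa^{1/2}\le\delta^2 .$$

**(iii) $\mathbb E|Y(Z^u)-X^u|\lesssim\delta^2$.** In the evolution from $Z^u$, particle 1 follows $\ell_j^u$ from the time it leaves $j$ until its next contact. Meanwhile, the other particles differ from $\omega_j$ only by the cone of $j$ in the gas without particle 1.

By (3.1) and the two-body flux formula, the configurations at the time of separation have intensity at most $C\alpha\Lambda\,dt$ times the law in Lemma 5.1. Here $n=N-1$, and $j$ is the distinguished particle of that lemma. So, except with probability $\lesssim\varepsilon^{1/2}$, the next contact is the first entrance of $\omega_j$ on $\ell_j^u$.

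Let $I'$ be the next $\delta$-window after $I$ in which particle 1 has a contact. Each window is the successor of at most one window with a contact. By stationarity, the probability that $I$ has a contact and $I'$ is not typical is therefore $\lesssim\delta^2$.

If $I'$ is typical, the velocity at its end is the two-body outcome of that entrance. Hence $Y(Z^u)=X(\ell_j^u,\omega_j)+O(\Lambda\delta)$. This error occurs only when there is a collision in $I$, which has probability $\lesssim\delta$.

**(iv) $X^u$ can be read from the record and $u$.** Predict the partner $j$ from the rounded states at $t_0$. Set $\Pi=0$ unless there is exactly one. Estimate the state of $\ell_j^u$ at time $t_0+\delta$ by

$$[z_1(t_0+\delta)]+\mathcal S_1\big([z_1]+(\sigma u,0),[z_j]\big)-\mathcal S_1\big([z_1],[z_j]\big),$$

where $\mathcal S_1$ is the first component of the two-body flow over $I$. By (2.2), the error is at most

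$$C\varepsilon^{3/2}+B\varepsilon^{-2}\sigma\varepsilon^{3/2}\le\varepsilon^{4/3}.$$

Define $\Pi$ by computing $X$ for this estimated line. In that computation, let each particle other than $1$ and $j$ move, in each $\tau$-window, along the straight line issued from its rounded state. Particles recorded as $\infty$ are ignored.

On $J$, the records of $Z$ and of $\omega_j$ differ only for labels in $\Delta(Z,1)\cup\Delta(Z\setminus1,j)$. By Lemma 4.1 and (3.1), the expected number of these labels is $\lesssim1$. Each contributes at most $2/\tau$ straight segments, and none of them depends on $u$. By (i), we may use the record of $\omega_j$ instead, with error $\lesssim\kappa/\tau\le\delta^2$.

The pair $(\ell_j^u,\omega_j)$ has intensity $\lesssim m\otimes\mu_{N-2}$, and this measure is invariant in time. Imagine adding a particle on the line at the start of a $\tau$-window. By (3.1) and Lemma 3.2, it would be typical in that window, except on a set of measure $\lesssim\tau^2$. This holds for all the $\tau$-windows of $J$, except on a set of measure $\lesssim\tau$.

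Off that set, the first entrance is correctly identified. Its time and outgoing velocity are predicted to within $B\varepsilon^{1/3}$. With Lemma 2.1, this gives $\mathbb E|X^u-\Pi|\lesssim\delta^2$.

The lemma follows from (ii), (iii) and (iv). ∎

### 7.3 Proof of (7.2)

Apply the kicks of §6 at time $t_0$. Since the $U_i$ are independent,

$$\sum_{i\in\mathcal K}\mathsf I(U_i;\hat{\mathcal O})\le\mathsf I(U;\hat{\mathcal O})\lesssim N\delta^6 .$$

So some $i\in\mathcal K$ has $\mathsf I(U_i;\hat{\mathcal O})\lesssim\delta^4$. By Pinsker's inequality, the law of $(\hat{\mathcal O},U_i)$ is within $\lesssim\delta^2$ of the product of its marginals, in total variation. The left side of (7.2) does not depend on which particle is tagged, so we tag particle $i$.

Let $Z$ and $\hat Z$ be the configurations at time $t_0$ before and after the kicks. Let $Z^\circ$ be the result of performing all the kicks except that of $i$.

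The configurations just before and just after the kick of $j$ both have law $\mu_N$, and they agree once $j$ is deleted. By (4.1), this kick changes the path of $i$ within time $3T_*$ with probability $\lesssim1/N$. Summing over $j\in\mathcal K\setminus\{i\}$ gives

$$\mathbb P\big(Y(Z)\ne Y(Z^\circ)\big)\lesssim\delta^2 .$$

Unless another particle is within $2\varepsilon$ of $x_i$, we have $\hat Z=(Z^\circ)^{U_i}$, that is, $Z^\circ=\hat Z^{-U_i}$. The configuration $Z^\circ$ has law $\mu_N$ and is independent of $U_i$. By (3.1), the law of $(\hat Z,-U_i)$ is therefore within $C\alpha\varepsilon$ of $\mu_N\otimes du$. So Lemma 7.1 applies to this pair.

Let $G$ be $\mathcal F_t$-measurable with $|G|\le1$. Since $t<t_0$, it is a function of $\hat{\mathcal O}$. With an error $\lesssim\delta^2$ at each step,

$$\mathbb E[G\,Y(Z)]\approx\mathbb E[G\,Y(\hat Z^{-U_i})]\approx\mathbb E[G\,\Pi(\hat{\mathcal O},-U_i)]\approx\mathbb E\Big[G\int\Pi(\hat{\mathcal O},u)\,du\Big]\approx0 .$$

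The first step is the comparison just made. The second and fourth are Lemma 7.1, and the third is Pinsker's bound. This proves (7.2), and hence Theorem 2. ∎

## 8. Proof of Theorem 1

Take $\gamma_0=\gamma_2$, and work first under $\mu_N$. Choose a grid of times whose mesh is a multiple of $\tau$ between $\alpha^{-9/10}$ and $2\alpha^{-9/10}$. Let $\bar z(t)$ be the rounded state of particle 1 at the last grid time not later than $t$. This process is adapted to $(\mathcal F_t)$. By Lemma 3.1, $\bar z-z_1\to0$ in probability, uniformly on bounded intervals.

**Tightness.** Let $f\in C_c^\infty$. Let $\varrho$ be a bounded stopping time with values in the grid, and let $G$ be bounded and $\mathcal F_\varrho$-measurable. The time $\varrho$ takes at most $\alpha$ values. Apply Theorem 2 with $p=2$ to each of them. Lemma 2.1 bounds the generator, and Lemma 3.1 controls the motion during the gap $\alpha^{-9/10}$. For $s\le1$, we obtain

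$$\big|\mathbb E\big[G\,\big(f(\bar z(\varrho+s))-f(\bar z(\varrho))\big)\big]\big|\le\|G\|_\infty\big(C_fs+o(1)\big).$$

Use this for $f^2$ with $G=1$, and for $f$ with $G=f(\bar z(\varrho))$. It follows that

$$\mathbb E\big|f(\bar z(\varrho+s))-f(\bar z(\varrho))\big|^2\le C_fs+o(1).$$

By Aldous's criterion [A], $f(\bar z)$ is tight. Its jumps tend to zero, so its limits are continuous. Hence $z_1$ is tight as a continuous path in the one-point compactification of $\mathbb T^3\times\mathbb R^3$.

**Identification of the limit.** The state $z_1(s)$ has law $m$, and $L_\alpha f\to Lf$ in $L^1(m)$ by Lemma 2.1. Theorem 2 therefore shows that every limit solves the martingale problem for $v\cdot\nabla_x+L$ on $C_c^\infty$, with initial law $m$.

The coefficients of $L$ are smooth and bounded, and its diffusion matrix is positive definite. The associated stochastic differential equation has locally Lipschitz coefficients of linear growth. So the martingale problem has a unique solution, and that solution does not explode [SV]. This proves the theorem for $g_0=1$.

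Multiplying by $g_0(z_1(0))$ gives the theorem for bounded continuous $g_0$. The general case follows by approximation in $L^1(m)$, since $z_1(0)$ has law $m$ under $\mu_N$. Finally, $L$ is symmetric in $L^2(M)$, so the density $g$ solves the stated equation. ∎
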